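\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{$\mathrm{(\roman{enumi})}$}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Hom}{\operatorname{Hom}}
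\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\id}{\operatorname{id}}

\title{Piecewise linear symplectic maps and rigidity \\ in Tamarkin category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use sheaves to study symplectic maps that are only piecewise linear or, more generally, bi-Lipschitz and subanalytic. The suspension of a Hamiltonian isotopy in this class is a singular Lagrangian cobordism. We quantize it as a limit for the interleaving distance, with the convergence controlled by Hofer's norm, and show that the microsupport of the limit is exactly the cobordism. It follows that Gromov's non-squeezing theorem, the energy--capacity inequality, the Arnol'd conjecture for tori and cotangent bundles, and the Eliashberg--Gromov theorem hold for such maps in every dimension.
\end{abstract}

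\section{Introduction}

A piecewise linear (PL) map is called symplectic if it is affine and symplectic on each top-dimensional simplex of some triangulation. Such maps were studied by Gratza \cite{Gra98}, and polyhedral symplectic geometry has since been taken up by Jauberteau--Rollin--Tapie \cite{JRT19}, Rollin \cite{Ro22} and Bertelson--Distexhe \cite{BD24}. A basic question about this category is whether it is rigid. Can a PL symplectic embedding squeeze a ball into a thinner cylinder? Must a PL Hamiltonian map have fixed points? To our knowledge, both questions have been open in dimension at least four. No smoothing theorem is available, so results on uniform limits of symplectic diffeomorphisms do not apply. Nor can the singular set be discarded, since a ball with a Lagrangian plane removed can be squeezed \cite{SSVZ}.

The microlocal theory of sheaves \cite{KS90,Tam18} is well suited to singular objects. Asano--Ike--Li \cite{AIL} quantize Lagrangian cobordisms and bound the interleaving distance between the two ends by the shadow of Cornea--Shelukhin \cite{CS19}. Their bound involves only the projection of the microsupport to the time--energy plane, and requires no smoothness.

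In this paper, we regard a PL Hamiltonian isotopy as a singular Lagrangian cobordism, quantize it with the help of the Hamiltonian stability of the interleaving distance, and determine the microsupport of the resulting sheaf. This answers both questions: the PL category is rigid.

\subsection{Main results}

Let $U\subset\bR^{2n}$ be open. We call $\varphi\colon U\to\bR^{2n}$ a \emph{tame symplectic embedding} if it is injective, locally bi-Lipschitz and subanalytic, and $D\varphi$ is symplectic almost everywhere. Every injective PL symplectic map is tame. A \emph{tame Hamiltonian isotopy} $(\phi,H)$ is a bi-Lipschitz subanalytic isotopy that satisfies Hamilton's equation almost everywhere for a Lipschitz subanalytic function $H$ (Definition~\ref{def:tame}). PL Hamiltonian isotopies are examples. We write $\phi_+$ for the final map of the isotopy.

Let $M$ be a closed connected real analytic manifold. A tame Hamiltonian isotopy of $T^*M$ has a suspension
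\[
 V=\bigl\{\bigl(\phi_s(y);\,s,-H_s(\phi_s(y))\bigr)\bigm| y\in 0_M,\ s\in\bR\bigr\}\subset T^*M\times T^*\bR,
\]
which is a Lipschitz Lagrangian cobordism between $0_M$ and $\phi_+(0_M)$. The first result quantizes it in the Tamarkin category.

\begin{theorem}[see Theorem~\ref{thm:quantization}]\label{thm:intro-quantization}
The sheaf quantizations of smooth approximations of $H$ converge to an object of $\cT(T^*(M\times\bR))$ whose microsupport in $\{\tau>0\}$ is exactly the conification of $V$.
\end{theorem}

\begin{remark}
The flows of the approximations are not known to converge to $\phi$. A priori, their trajectories may linger near a face of the triangulation and leave it with a delay. We show that the microsupport of the limit does not see such trajectories: they would give it a free boundary, which the involutivity theorem forbids.
\end{remark}

The second result is the Arnol'd conjecture. Let $\cl(M)$ be the maximal length of a non-zero product of classes of positive degree in $H^*(M;\mathbb F_2)$.

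\begin{theorem}[see Theorem~\ref{thm:intersection} and Corollary~\ref{cor:torus}]\label{thm:intro-arnold}
For a tame Hamiltonian isotopy of $T^*M$, one has $\#(\phi_+(0_M)\cap 0_M)\ge\cl(M)+1$. For a tame Hamiltonian isotopy of a linear symplectic torus $\bT^{2n}$, the map $\phi_+$ has at least $2n+1$ contractible fixed points.
\end{theorem}

The third result is the non-squeezing theorem. We deduce it from an energy--capacity inequality, which also shows that Hofer's norm is non-degenerate on tame Hamiltonian maps of $\bR^{2n}$. Let $B(r)\subset\bR^{2n}$ be the open ball of radius $r$.

\begin{theorem}[see Theorem~\ref{thm:energy} and Corollary~\ref{cor:nonsqueezing}]\label{thm:intro-nonsqueezing}
Let $\varphi\colon B(r)\to\bR^{2n}$ be a tame symplectic embedding. If the projection of its image to the $(q_1,p_1)$-plane lies in an open topological disc of area $A$, then $\pi r^2\le A$.
\end{theorem}

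The last result is the Eliashberg--Gromov theorem.

\begin{theorem}[see Theorem~\ref{thm:C0}]\label{thm:intro-C0}
A diffeomorphism that is a locally uniform limit of tame symplectic embeddings is symplectic.
\end{theorem}

\begin{remark}
We do not prove that PL symplectic maps can be approximated by smooth symplectic maps. We also do not know whether the theorems hold for bi-Lipschitz maps that are not subanalytic.
\end{remark}

\subsection{Related work}

In the smooth case, the statements above are due to Gromov \cite{Gr85}, Conley--Zehnder \cite{CZ83}, Hofer \cite{Ho85,Ho90} and Eliashberg \cite{El87}. Non-squeezing passes to uniform limits of smooth symplectic embeddings, but the Arnol'd conjecture does not. It holds for Hamiltonian homeomorphisms of surfaces \cite{Mat00}, while in higher dimensions Buhovsky--Humili\`ere--Seyfaddini \cite{BHS18} constructed Hamiltonian homeomorphisms with a single fixed point. So Theorem~\ref{thm:intro-arnold} would not follow from a smoothing theorem alone. Further examples in which removing a set of codimension two destroys rigidity appear in \cite{HHO,OS}.

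Limits of sheaves for the interleaving distance were constructed by Asano--Ike \cite{AI24} and Guillermou--Viterbo \cite{GV24}, and have been applied to non-smooth curves and Lagrangians \cite{AIpeg,CT26}. In those applications the geometric object is given as a limit of smooth ones, and the microsupport is bounded by passing to the limit. Here no such approximation is given. The propagation theorem that replaces it (Theorem~\ref{thm:propagation}) is the main new ingredient. Humili\`ere--Leclercq--Seyfaddini \cite{HLS15} proved a related rigidity statement for the characteristics of smooth coisotropic submanifolds.

The idea of applying the involutivity theorem to a limit of sheaves comes from Guillermou's proof of the Eliashberg--Gromov theorem \cite{Gu23}. Once Theorem~\ref{thm:intro-quantization} is known, the applications follow the classical scheme of Viterbo \cite{Vi92}, in the sheaf-theoretic form of \cite{Vic13,AI24}.

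\section{Preliminaries}

We collect the results that we use. The coefficient field is $\bfk=\mathbb F_2$. On a cotangent bundle, $\lambda$ is the Liouville form, $\omega=d\lambda$, and $\omega(X_H,\cdot)=-dH$. We identify $\bR^{2n}$ with $T^*\bR^n$.

\subsection{Microsupports of sheaves}

For a manifold $X$, let $\Sh(X)$ be the unbounded derived category of sheaves of $\bfk$-vector spaces, and let $\MS(F)\subset T^*X$ be the microsupport of $F$ \cite{KS90,RS18}.

Let $R$ be a subset of a manifold and $z\in R$. In local coordinates, the cone $C_z(R)$ consists of the limits of $c_k(z_k-z)$, and the cone $C_z(R,R)$ consists of the limits of $c_k(z_k-z_k')$. Here $c_k>0$, and $z_k,z_k'\in R$ tend to $z$. A locally closed subset $R$ of a symplectic manifold is \emph{involutive} if, for each $z\in R$, every vector that is $\omega$-orthogonal to $C_z(R,R)$ belongs to $C_z(R)$.

\begin{theorem}[{\cite[Thm.~6.5.4]{KS90}; \cite{GV24} for unbounded complexes}]\label{thm:involutivity}
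For every $F\in\Sh(X)$, the set $\MS(F)\setminus 0_X$ is involutive.
\end{theorem}

For $M$ closed and $F\in\Sh(M\times\bR_t)$, we set
\[
 Z_a(F)=\{x\in M\mid (x,a;0,1)\in\MS(F)\},
\]
and call $a$ a \emph{critical value} of $F$ if $Z_a(F)\neq\varnothing$. The critical values form a closed set. By the microlocal Morse lemma \cite[Cor.~5.4.19]{KS90}, if $[a,b)$ contains no critical value, then
\begin{equation}\label{eq:morse}
 \Gamma_{M\times[b,\infty)}(M\times\bR;F)\xrightarrow{\ \sim\ }\Gamma_{M\times[a,\infty)}(M\times\bR;F).
\end{equation}

\subsection{Tamarkin category and interleaving distance}

Let $\tau$ be the covariable of $t$. The Tamarkin category $\cT(T^*X)$ is the quotient of $\Sh(X\times\bR_t)$ by the sheaves with microsupport in $\{\tau\le0\}$ \cite{Tam18,GS14}. The set $\MS_+(F)=\MS(F)\cap\{\tau>0\}$ is well defined for its objects. Translation in $t$ gives functors $T_a$, with natural morphisms $\tau_{a,b}\colon T_a\to T_b$ for $a\le b$.

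Let $a,b\ge0$. Following \cite[Sect.~2.2]{AIL}, a pair $(F,G)$ is \emph{weakly $(a,b)$-isomorphic} if there are $u,u'\colon F\to T_aG$ and $v,v'\colon G\to T_bF$ with
\[
 T_av\circ u\simeq\tau_{0,a+b},\quad T_bu'\circ v'\simeq\tau_{0,a+b},\quad
 \tau_{a,2a}\,u\simeq\tau_{a,2a}\,u',\quad \tau_{b,2b}\,v\simeq\tau_{b,2b}\,v'.
\]
The \emph{interleaving distance} $d(F,G)$ is the infimum of $a+b$ over such pairs. It does not increase under inverse images by maps of the base $X$.

Consider a family of sheaves over an interval $J_\nu$, and let $\varrho$ be the covariable of $\nu$. Its \emph{shadow} is the set of points $(\nu,\varrho/\tau)\in T^*J$ coming from $\MS_+$. By \cite[Sect.~4.2]{AIL}, the area of the filled shadow of a cobordism bounds the distance between its ends, up to translation. We need the following earlier estimate, which corresponds to a rectangular shadow.

\begin{proposition}[{\cite[Prop.~4.15]{AI20}, \cite[Sect.~2.2]{AIL}}]\label{prop:shadow}
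Let $J\supset[0,1]$ be an open interval and $a,b\ge0$. Suppose that $\cH\in\Sh(X\times J\times\bR_t)$ satisfies $\MS(\cH)\subset\{\tau\ge0,\ -b\tau\le\varrho\le a\tau\}$. Then $(\cH|_{\nu=0},\cH|_{\nu=1})$ is weakly $(a+\varepsilon,b+\varepsilon)$-isomorphic for all $\varepsilon>0$.
\end{proposition}

\begin{proposition}[{\cite[Cor.~4.5]{AI24}, \cite[Props.~6.22 and 6.26]{GV24}}]\label{prop:limit}
Every Cauchy sequence $(F_k)$ in $\cT(T^*X)$ has a limit $F$, and every limit satisfies
\[
 \MS_+(F)\subset\bigcap_k\overline{\bigcup_{l\ge k}\MS_+(F_l)}.
\]
\end{proposition}

The distance used in these references is equivalent to $d$. Applying the proposition to constant sequences, we see that objects at distance zero have the same $\MS_+$.

\subsection{Sheaf quantization of smooth Hamiltonian isotopy}\label{subsec:GKS}

From now on, $M$ is a closed connected real analytic manifold. We fix a Riemannian metric on $M$ and give $T^*M$ the induced complete metric. A \emph{Hamiltonian} is a bounded Lipschitz function $H$ on $T^*M\times\bR_s$ that vanishes for $|s|$ large.

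If $H$ is smooth, its vector field is bounded, so it has a complete flow $\phi_s$. We normalize the flow by $\phi_s=\id$ for $s\ll0$. Define the \emph{action} by
\begin{equation}\label{eq:action}
 \cA(y,s)=\int_{-\infty}^s\Bigl(H_{s'}(\phi_{s'}(y))-\lambda\bigl(\partial_{s'}\phi_{s'}(y)\bigr)\Bigr)\,ds'.
\end{equation}
We write $\phi_+$ and $\cA_+$ for $\phi_s$ and $\cA(\cdot,s)$ with $s\gg0$.

Use coordinates $(x,s,t;\xi,\sigma,\tau)$ on $T^*(M\times\bR_s\times\bR_t)$. For $y\in T^*M$, $t_0,s\in\bR$ and $\tau>0$, write $\phi_s(y)=(x,p)$ and put
\begin{equation}\label{eq:Psi}
 \Psi(y,t_0,\tau,s)=\bigl(x,\,s,\,t_0+\cA(y,s);\ \tau p,\,-\tau H_s(x,p),\,\tau\bigr).
\end{equation}
The conification of the suspension and that of its positive end are
\begin{align*}
 \Lambda^H&=\Psi\bigl(0_M\times\{0\}\times\bR_{>0}\times\bR\bigr),\\
 \Lambda^H_+&=\{(x,\cA_+(y);\tau p,\tau)\mid y\in0_M,\ (x,p)=\phi_+(y),\ \tau>0\}.
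\end{align*}

By Guillermou--Kashiwara--Schapira \cite[Thm.~3.7 and Prop.~3.12]{GKS}, there is a unique sheaf $\cF^H$ on $M\times\bR_s\times\bR_t$ that equals $\bfk_{\{t\ge0\}}$ for $s\ll0$ and has microsupport $\Lambda^H$ outside the zero section. (To apply their theorem, cut $H$ off away from the trajectories of $0_M$.) For $s\gg0$, this sheaf is the pull-back of a sheaf $F^H$ on $M\times\bR_t$ with $\MS_+(F^H)=\Lambda_+^H$. The construction also works with a further parameter \cite[Rem.~3.9]{GKS}. For $H=0$, the sheaf $F^H$ is $\one\coloneqq\bfk_{M\times[0,\infty)}$.

\subsection{Definable sets}

\emph{Definable} means definable in the o-minimal structure $\bR_{\mathrm{an},\exp}$ \cite{DM94}. The restriction of a continuous subanalytic map to a compact box is globally subanalytic, hence definable. We use the following facts.
\begin{enumerate}
\item[(D1)] Given finitely many definable sets and a definable map, there is a cylindrical decomposition into finitely many $C^2$ cells that is compatible with the sets, and on each cell of which the map is $C^2$ \cite[Sect.~4]{DM96}.
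\item[(D2)] For a non-empty definable set $S$, one has $\dim(\overline S\setminus S)<\dim S$. If the fibres of $S$ over a definable set of dimension $j$ are all infinite, then $\dim S\ge j+1$ \cite[Ch.~4]{vdD98}.
\item[(D3)] If $h(y,s)$ is bounded and globally subanalytic on a compact box, then $\int_{s_0}^sh(y,s')\,ds'$ is a definable function of $(y,s)$ \cite[Thm.~1]{CLR00}.
\end{enumerate}

\section{Sheaf quantization of tame Hamiltonian isotopy}

This section proves Theorem~\ref{thm:intro-quantization}. We first show that $\Psi$ preserves the Liouville form in the tame case. We then prove that involutive sets propagate along the trajectories of any such map, and apply this to a limit of sheaves.

\subsection{Tame isotopies and their action}

\begin{definition}\label{def:tame}
Let $P$ be $T^*M$, $\bR^{2n}$, or a linear symplectic torus. A \emph{tame Hamiltonian isotopy} of $P$ is a pair $(\phi,H)$ with the following properties.
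\begin{enumerate}
\item The function $H\colon P\times\bR\to\bR$ is bounded, Lipschitz and subanalytic, and vanishes for $|s|$ large.
\item The map $(y,s)\mapsto(\phi_s(y),s)$ is a locally bi-Lipschitz subanalytic homeomorphism of $P\times\bR$, and $\phi_s=\id$ for $s\ll0$.
\item For almost every $(y,s)$, the derivative $D\phi_s(y)$ is symplectic and $\partial_s\phi_s(y)=X_{H_s}(\phi_s(y))$.
\end{enumerate}
For $P=T^*M$, we define $\cA$, $\Psi$, $\Lambda^H$ and $\Lambda^H_+$ by the formulas of Sect.~\ref{subsec:GKS}.
\end{definition}

\begin{example}
Consider a level-preserving PL homeomorphism of $\bT^{2n}\times[0,1]$ that starts at the identity. Assume that each $\phi_s$ is symplectic and that the velocity field $X_s$ is Hamiltonian, meaning that $\omega(X_s,\cdot)$ is exact for almost all $s$.

On each top-dimensional simplex of the target, $X_s$ is constant. The Hamiltonian there is thus a linear function of the point plus a function of $s$. Between two consecutive time levels that contain vertices, no facet is horizontal. Continuity across the facets then forces these functions of $s$ to differ by affine functions. So on each such time interval the Hamiltonian can be chosen continuous and PL. After a piecewise polynomial $C^1$ change of time whose derivative vanishes at the vertex times, the isotopy is tame.
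\end{example}

\begin{lemma}\label{lem:paths}
Let $f$ be a locally Lipschitz map between manifolds, and let $\eta$ be a smooth $1$-form on the target with $f^*\eta=0$ almost everywhere. Then $\int_{f\circ\gamma}\eta=0$ for every Lipschitz path $\gamma$. In particular, $f^*\eta$ vanishes on every $C^1$ submanifold to which the restriction of $f$ is $C^1$.
\end{lemma}
\begin{proof}
We may work in charts. By Fubini's theorem, the integral vanishes for almost every small translate $\gamma+v$. It is continuous in $v$, because uniformly Lipschitz paths that converge uniformly have weakly-$*$ convergent derivatives.
\end{proof}

\begin{lemma}\label{lem:action}
For a tame Hamiltonian isotopy of $T^*M$, the action $\cA$ is locally Lipschitz and locally definable, and almost everywhere on $T^*M\times\bR$ one has
\begin{equation}\label{eq:dA}
 d\cA=\lambda-\phi^*\lambda+(H\circ\phi)\,ds.
\end{equation}
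Here $\phi$ denotes the map $(y,s)\mapsto\phi_s(y)$, and $H\circ\phi$ the function $H_s(\phi_s(y))$.
\end{lemma}
\begin{proof}
Let $\eta$ be the right-hand side of \eqref{eq:dA}. It is locally bounded and vanishes for $s\ll0$. Pull-back by a Lipschitz map commutes with $d$ in the sense of distributions, so
\[
 d\eta=\omega-\phi^*\omega+d(H\circ\phi)\wedge ds.
\]
This is zero by Definition~\ref{def:tame}(iii). The chain rule is valid almost everywhere here, since bi-Lipschitz maps preserve null sets.

Hence $\eta=d\cA'$ for a locally Lipschitz function $\cA'$ that vanishes for $s\ll0$. Lemma~\ref{lem:paths}, applied to the lines $\{y\}\times\bR$, gives $\cA'=\cA$. The integrand of \eqref{eq:action} is bounded and globally subanalytic on compact boxes, so $\cA$ is locally definable by (D3).
\end{proof}

\subsection{Propagation of involutive sets}

The main result of this subsection is the following. We denote by $s$ the coordinate on $I$, and call $\partial_s$ the vertical direction.

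\begin{theorem}\label{thm:propagation}
Let $D\subset\bR^m$ be a bounded open box, $I$ a bounded open interval, and $\pr\colon D\times I\to D$ the projection. Let $\Psi\colon D\times I\to\bR^{2N}$ be definable and bi-Lipschitz onto its image. Assume that $\Psi^*\lambda=\pr^*\eta$ almost everywhere, for a smooth $1$-form $\eta$ on $D$.

If $R$ is a relatively closed subset of $\Psi(D\times I)$ that is involutive, then $\widetilde R=\Psi^{-1}(R)$ is a union of lines $\{y\}\times I$.
\end{theorem}

We first cut $D\times I$ into pieces on which $\Psi$ is regular up to the boundary.

\begin{lemma}\label{lem:bands}
There are closed definable subsets $D=D_m\supset\dots\supset D_0\supset D_{-1}=\varnothing$ with the following property. Each point of $D_j\setminus D_{j-1}$ has a neighborhood $U\subset D\setminus D_{j-1}$ such that $B=U\cap D_j$ is a $C^2$ submanifold, and there are $C^2$ functions
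\[
 \inf I=f_0<f_1<\dots<f_l=\sup I
\]
on $B$ for which:
\begin{enumerate}
\item $\Psi$ is $C^2$ on each band $Y_i=\{(y,s)\in B\times I\mid f_i(y)<s<f_{i+1}(y)\}$;
\item $\Psi$ is $C^1$ up to the boundary on the closure $\overline Y_i$ of $Y_i$ in $B\times I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $D_j$ has been constructed and $\dim D_j\le j$. Apply (D1) to $D_j\times I$ and $\Psi$. Over each base cell $B\subset D_j$ of dimension $j$, this gives functions $f_i$ satisfying (i).

Identify such a cell with an open subset of $\bR^j$, and a band over it with $B\times(0,1)$ by linear interpolation. Let $\psi$ be $\Psi$ in these coordinates. The derivative $d\psi$ is definable and continuous. It is bounded near each point of $B\times\{0,1\}$, because $\Psi$ is Lipschitz.

The graph of $d\psi$ has dimension $j+1$, so its frontier has dimension at most $j$. The fibre of the frontier over $(y,0)$ is the set of limit values of $d\psi$ at $(y,0)$. By (D2), this set is finite for $y$ outside a definable set of dimension less than $j$. It is also non-empty and connected, being a decreasing intersection of compact connected sets. So for these $y$ it is a single point. The same holds at $(y,1)$. Away from the closure of the exceptional set, $d\psi$ therefore extends continuously to the boundary, which gives (ii).

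Let $D_{j-1}$ be the closure in $D$ of the union of the exceptional sets, the base cells in $D_j$ of dimension less than $j$, and the frontiers in $D$ of those of dimension $j$. Then $\dim D_{j-1}\le j-1$ by (D2). Near each point of $D_j\setminus D_{j-1}$, the set $D_j$ coincides with a single cell.
\end{proof}

The next lemma is the only place where involutivity is used.

\begin{lemma}\label{lem:cone}
Let $z\in\widetilde R$, and suppose that near $z$ the set $\widetilde R$ is contained in a closed band $\overline Y_i$. Then both $\partial_s$ and $-\partial_s$ belong to $C_z(\widetilde R)$.
\end{lemma}
\begin{proof}
Let $L$ be the derivative of $\Psi|_{\overline Y_i}$ at $z$. It is injective, since $\Psi$ is bi-Lipschitz. The map $\Psi$ is a homeomorphism onto its image and is $C^1$ up to the boundary on $\overline Y_i$. Hence
\[
 C_{\Psi(z)}(R,R)\subset\operatorname{im}L,\qquad C_{\Psi(z)}(R)=L\bigl(C_z(\widetilde R)\bigr).
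\]
By Lemma~\ref{lem:paths}, the identity $\Psi^*\lambda=\pr^*\eta$ holds on $Y_i$. Since $\Psi$ is $C^2$ there, we get $\Psi^*\omega=\pr^*d\eta$ on $Y_i$, and then on $\overline Y_i$ by continuity. So the vectors $\pm L\partial_s$ are $\omega$-orthogonal to $\operatorname{im}L$. By involutivity, they lie in $C_{\Psi(z)}(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:propagation}]
We show by descending induction on $j$ that, for $y\in D\setminus D_j$, the line $\{y\}\times I$ is either contained in $\widetilde R$ or disjoint from it. There is nothing to prove for $j=m$. Assume the claim for $j$. Let $y_0\in D_j\setminus D_{j-1}$, and suppose that $\{y_0\}\times I\not\subset\widetilde R$. We must show that this line misses $\widetilde R$.

\textbf{Step 1: Reduction to the bands.} Take $U$, $B$ and $Y_i$ as in Lemma~\ref{lem:bands}. Since $\widetilde R$ is closed, there is a point $(y_0,s_0)\notin\widetilde R$ in some open band $Y_{i_0}$. Shrink $U$ so that $U\times\{s_0\}$ misses $\widetilde R$ and $B\times\{s_0\}\subset Y_{i_0}$. By the induction hypothesis, $\widetilde R$ misses every line over $U\setminus D_j$. Hence
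\[
 \widetilde R\cap(U\times I)\subset B\times I.
\]

\textbf{Step 2: Propagation inside a band.} We claim that $\widetilde R\cap Y_i$ is a union of vertical segments of $Y_i$. This is Nagumo's invariance argument \cite{Na42}. By Step~1 and Lemma~\ref{lem:cone}, we have $\pm\partial_s\in C_{z'}(\widetilde R)$ at every $z'\in\widetilde R\cap Y_i$.

Fix $z\in\widetilde R\cap Y_i$ and put $g(u)=\operatorname{dist}(z+u\partial_s,\widetilde R)$. For small $u\ge0$, the distance is attained at some $z'\in\widetilde R\cap Y_i$. There are $h_k\downarrow0$ with $\operatorname{dist}(z'+h_k\partial_s,\widetilde R)=o(h_k)$, and so $g(u+h_k)\le g(u)+o(h_k)$. The continuous function $g$ thus has non-positive lower right derivative for small $u\ge0$. Since $g(0)=0$, it vanishes there. The same argument applies to $u\le0$. So $\widetilde R$ meets each vertical segment of $Y_i$ in an open and closed set, which proves the claim. In particular, $\widetilde R$ misses $Y_{i_0}$.

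\textbf{Step 3: Crossing to the next band.} Suppose that $\widetilde R$ misses $Y_i$ and that $i+1<l$. If $z\in\widetilde R$ lies on the graph of $f_{i+1}$, then near $z$ the set $\widetilde R$ is contained in $\overline Y_{i+1}$. Lemma~\ref{lem:cone} gives $-\partial_s\in C_z(\overline Y_{i+1})$. This is impossible, because $z$ is on the lower boundary of $\overline Y_{i+1}$ and $-\partial_s$ points strictly outward.

So $\widetilde R$ misses the graph of $f_{i+1}$. Every vertical segment of $Y_{i+1}$ has an endpoint on this graph, and $\widetilde R$ is closed. By Step~2, $\widetilde R$ misses $Y_{i+1}$. The same argument works downward. Starting from $Y_{i_0}$, we conclude that $\widetilde R$ misses $B\times I$, which completes the induction.
\end{proof}

\subsection{Sheaf quantization of the suspension}

For Hamiltonians $G$ and $G'$, set
\[
 e(G,G')=\int_\bR\sup\,\max(G_s-G_s',0)\,ds.
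\]

\begin{proposition}\label{prop:cauchy}
Let $G$ and $G'$ be smooth. For every $\varepsilon>0$, the pairs $(\cF^G,\cF^{G'})$ and $(F^G,F^{G'})$ are weakly $(e(G,G')+\varepsilon,\,e(G',G)+\varepsilon)$-isomorphic.
\end{proposition}
\begin{proof}
Quantize the family $G^\nu=(1-\nu)G+\nu G'$, for $\nu\in(-1,2)$, and let $\phi^\nu$ and $\cA^\nu$ be its flow and action. We obtain a sheaf $\cH$ whose slices at $\nu=0$ and $\nu=1$ are $\cF^G$ and $\cF^{G'}$. The Liouville form vanishes on its microsupport, so there
\[
 \varrho/\tau=-\partial_\nu\cA^\nu-\lambda(\partial_\nu\phi^\nu_s)=\int_{-\infty}^s(G_{s'}-G'_{s'})(\phi^\nu_{s'}(y))\,ds'.
\]
The second equality is the first variation formula for the action. Thus the shadow of $\cH$ lies between the heights $-e(G',G)$ and $e(G,G')$. Apply Proposition~\ref{prop:shadow} with $X=M\times\bR_s$, and then restrict to a large value of $s$.
\end{proof}

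Let $H$ be any Hamiltonian. By the usual smoothing of Lipschitz functions, it is a uniform limit of smooth Hamiltonians $H_k$ that vanish for $|s|\ge s_1$, with $s_1$ independent of $k$. By Propositions~\ref{prop:cauchy} and \ref{prop:limit}, the sequences $\cF^{H_k}$ and $F^{H_k}$ converge. We denote limits by $\cF^H$ and $F^H$. They are well defined up to distance zero.

\begin{theorem}\label{thm:quantization}
For a tame Hamiltonian isotopy $(\phi,H)$ of $T^*M$, one has
\[
 \MS_+(\cF^H)=\Lambda^H,\qquad\MS_+(F^H)=\Lambda_+^H.
\]
\end{theorem}
\begin{proof}
Set $R=\MS_+(\cF^H)$. Since $H_k\to H$ uniformly, Proposition~\ref{prop:limit} gives
\[
 R\subset\Sigma\coloneqq\{\tau>0,\ \sigma=-\tau H_s(x,\xi/\tau)\}.
\]
The set $R$ is closed in $\Sigma$, and it is involutive by Theorem~\ref{thm:involutivity}.

By Lemma~\ref{lem:action}, the map $\Psi$ of \eqref{eq:Psi} is a locally definable, locally bi-Lipschitz homeomorphism onto $\Sigma$. By \eqref{eq:dA}, almost everywhere
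\[
 \Psi^*(\xi\,dx+\sigma\,ds+\tau\,dt)=\tau\bigl(\phi^*\lambda-(H\circ\phi)\,ds+dt_0+d\cA\bigr)=\tau(\lambda+dt_0).
\]
This is a smooth form in the variables $(y,t_0,\tau)$ alone. So Theorem~\ref{thm:propagation} applies on small boxes in analytic charts. It shows that $\Psi^{-1}(R)$ meets each line $\{(y,t_0,\tau)\}\times\bR_s$ in an open and closed set. Hence $\Psi^{-1}(R)$ is a union of such lines.

Over $\{s<-s_1\}$, the object $\cF^H$ is at distance zero from $\bfk_{\{t\ge0\}}$. So the lines that occur are exactly those with $y\in0_M$ and $t_0=0$, that is, $R=\Lambda^H$. Over $\{s>s_1\}$, the object $\cF^H$ is at distance zero from the pull-back of $F^H$. This gives the second equality.
\end{proof}

\section{Spectral invariants and rigidity}

We now attach spectral invariants to the sheaf $F^H$. Theorem~\ref{thm:quantization} shows that they are actions of true trajectories, and the remaining results follow from this.

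\subsection{Spectral invariants and interleaving distance}

For $F\in\cT(T^*M)$, set
\[
 V_a(F)=H^*\Hom(T_a\one,F)=H^*_{M\times[a,\infty)}(M\times\bR;F).
\]
The equality holds for any representative of $F$, because $T_a\one$ is left orthogonal to the sheaves with microsupport in $\{\tau\le0\}$ \cite{GS14}. These groups are $H^*(M)$-modules, with maps $V_b\to V_a$ for $a\le b$. Let $V_{-\infty}(F)$ be their colimit as $a\to-\infty$.

If $(F,G)$ is weakly $(a,b)$-isomorphic, then $u\colon F\to T_aG$ induces maps $V_c(F)\to V_{c-a}(G)$. The defining relations show that the induced map on $V_{-\infty}$ is bijective. So if $d(F,\one)<\infty$, then $V_{-\infty}(F)\simeq H^*(M)$ as a graded module. This isomorphism is unique, since $H^0(M)=\mathbb F_2$. For a non-zero class $\alpha\in H^*(M)$, define
\[
 c(\alpha,F)=\sup\{a\mid\alpha\in\operatorname{im}(V_a(F)\to V_{-\infty}(F))\}.
\]
For a pair as above we have $c(\alpha,F)\le c(\alpha,G)+a$. Since $c(\alpha,\one)=0$, the numbers $c(\alpha,F)$ are finite.

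For a Hamiltonian $H$, put $c(\alpha,H)=c(\alpha,F^H)$. Proposition~\ref{prop:cauchy} and passage to the limit give, for all Hamiltonians $G$ and $G'$,
\begin{equation}\label{eq:stability}
 c(\alpha,G)\le c(\alpha,G')+e(G,G').
\end{equation}

The next lemma is the Lusternik--Schnirelmann principle.

\begin{lemma}\label{lem:LS}
Suppose $d(F,\one)<\infty$, and let $a=c(\alpha,F)$.
\begin{enumerate}
\item The number $a$ is a critical value of $F$.
\item If $\alpha\beta\ne0$, then $c(\alpha\beta,F)\ge a$. The inequality is strict if $a$ is an isolated critical value and $\beta$ vanishes on a neighborhood of $Z_a(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Otherwise $V_{a+\varepsilon}\to V_{a-\varepsilon}$ is bijective for small $\varepsilon$ by \eqref{eq:morse}, contrary to the definition of $a$.

(ii) The weak inequality holds because the maps $V_b\to V_{-\infty}$ are $H^*(M)$-linear. For the strict one, choose $\varepsilon$ so that $a$ is the only critical value in $[a-\varepsilon,a+\varepsilon]$. Then $V_a\simeq V_{a-\varepsilon}$ by \eqref{eq:morse}, so $\alpha$ lifts to some $\tilde\alpha\in V_a$.

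Let $\cM$ be the restriction of $\Gamma_{M\times[a,\infty)}F$ to $M\times\{a\}$. By the definition of the microsupport, $\cM$ is supported in $Z_a(F)$. By \eqref{eq:morse}, the group $V_{a+\varepsilon}$ does not change as $\varepsilon$ decreases. Since $M$ is compact, letting $\varepsilon\to0$ gives an $H^*(M)$-linear exact sequence
\[
 V_{a+\varepsilon}\to V_a\to H^*(M;\cM).
\]
The class $\beta$ acts by zero on the last term. Hence $\tilde\alpha\beta$ lifts to $V_{a+\varepsilon}$.
\end{proof}

\begin{proposition}\label{prop:spectrum}
Let $(\phi,H)$ be a smooth or tame Hamiltonian isotopy of $T^*M$. Then
\[
 Z_a(F^H)=\{\phi_+(y)\mid y\in0_M,\ \phi_+(y)\in0_M,\ \cA_+(y)=a\}.
\]
The set of critical values of $F^H$ has measure zero, and it is finite in the tame case.
\end{proposition}
\begin{proof}
The formula restates $\MS_+(F^H)=\Lambda_+^H$. Let $S=0_M\cap\phi_+^{-1}(0_M)$. In the smooth case, $d\cA_+=\lambda-\phi_+^*\lambda$ shows that $S$ consists of critical points of $\cA_+|_{0_M}$, and Sard's theorem applies.

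In the tame case, $S$ is compact and subanalytic, so it is a finite union of connected $C^2$ cells. For a Lipschitz path $\gamma$ in $S$, both $\gamma$ and $\phi_+\circ\gamma$ lie in $0_M$. By \eqref{eq:dA} and Lemma~\ref{lem:paths}, $\cA_+$ takes the same value at the two ends of $\gamma$. So it is constant on each cell.
\end{proof}

\subsection{Application to Lagrangian intersection}\label{subsec:intersection}

\begin{theorem}\label{thm:intersection}
For a tame Hamiltonian isotopy of $T^*M$, one has
\[
 \#\bigl(\phi_+(0_M)\cap0_M\bigr)\ge\cl(M)+1.
\]
\end{theorem}
\begin{proof}
We may assume that the intersection is finite. By Proposition~\ref{prop:spectrum}, the sets $Z_a(F^H)$ are finite, pairwise disjoint subsets of it. Every class of positive degree vanishes near a finite set. Take classes $\beta_1,\dots,\beta_l$ of positive degree with non-zero product, where $l=\cl(M)$. By Lemma~\ref{lem:LS},
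\[
 c(1,H)<c(\beta_1,H)<\dots<c(\beta_1\cdots\beta_l,H),
\]
and each of these $l+1$ numbers is a critical value.
\end{proof}

Let $\bT=\bR^{2n}/\Gamma$ for a lattice $\Gamma$. The linear map
\[
 (z,w)\mapsto\Bigl(\frac{z+w}2,\ \omega(w-z,\cdot)\Bigr)
\]
identifies $(\bR^{2n}\times\bR^{2n},-\omega\oplus\omega)$ with $T^*\bR^{2n}$, and the diagonal with the zero section. The quotient by the diagonal action of $\Gamma$ is $T^*\bT$.

Given a smooth or tame Hamiltonian isotopy $(\phi,H)$ of $\bT$, lift it to an isotopy $\tilde\phi$ of $\bR^{2n}$. Then $(z,w)\mapsto(z,\tilde\phi_s(w))$ is a smooth or tame Hamiltonian isotopy of $T^*\bT$, with Hamiltonian $H_s(w)$. We use it to define $F^H$ and $c(\alpha,H)$. The intersection points with the zero section are the fixed points of $\tilde\phi_+$ modulo $\Gamma$, that is, the contractible fixed points of $\phi_+$. A point $z$ with constant trajectory has action $\int H_s(z)\,ds$. Since $\cl(\bT)=2n$, we obtain the following.

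\begin{corollary}\label{cor:torus}
For a tame Hamiltonian isotopy of $\bT$, the map $\phi_+$ has at least $2n+1$ contractible fixed points.
\end{corollary}

\subsection{Application to non-squeezing}

For a compactly supported Hamiltonian $Q$ on $\bR^{2n}$, write $\|Q\|=\int(\max Q_s-\min Q_s)\,ds$.

\begin{theorem}\label{thm:energy}
Let $\varphi$ be a tame symplectic embedding of a neighborhood of $\overline{B(r)}$ into $\bR^{2n}$, and set $K=\varphi(\overline{B(r)})$. Let $(\theta,Q)$ be a compactly supported Hamiltonian isotopy of $\bR^{2n}$, smooth or tame, with $\theta_+(K)\cap K=\varnothing$. Then $\|Q\|\ge\pi r^2$.
\end{theorem}
\begin{proof}
Choose a compact neighborhood $K'$ of $K$ that is still displaced by $\theta_+$. After translating time, we may assume $Q_s=0$ for $s\le3$. Place $K'$ and the support of the isotopy in the interior of a fundamental domain of a large torus $\bT$. Let $\mu$ be the top class of $\bT$, and fix $0<m<\pi r^2$.

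\textbf{Step 1: A tame isotopy supported in $K$.} Choose a non-increasing, piecewise quadratic $C^1$ function $g$ on $[0,\infty)$ that equals $m$ near $0$, vanishes on $[\pi r^2,\infty)$, and satisfies $-1<g'<0$ wherever $0<g<m$. Put $G(z)=g(\pi|z|^2)$.

The flow $\rho_u$ of $G$ rotates the sphere through $z$ by the angle $2\pi u\,|g'(\pi|z|^2)|$. It is bi-Lipschitz and subanalytic for $u\in[0,1]$. Every fixed point of $\rho_1$ has a constant trajectory, on which $G$ is $0$ or $m$.

Let $\chi$ be a non-decreasing piecewise polynomial $C^1$ function with $\chi=0$ for $s\le0$ and $\chi=1$ for $s\ge1$. On $K$, set
\[
 \psi_s=\varphi\circ\rho_{\chi(s)}\circ\varphi^{-1},\qquad H_s=\chi'(s)\,G\circ\varphi^{-1},
\]
and extend them by the identity and by zero. By the chain rule, $(\psi,H)$ is a tame Hamiltonian isotopy of $\bT$. Replacing $\chi$ by $u\chi$ shows that $uH$ also generates one, for each $u\in[0,1]$.

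\textbf{Step 2: $c(\mu,H)=m$.} By Proposition~\ref{prop:spectrum}, the critical values of $F^H$ lie in $\{0,m\}$, and $\varphi(0)\notin Z_0(F^H)$. Hence $\mu$ vanishes on a neighborhood of $Z_0(F^H)$. By Lemma~\ref{lem:LS}, both $c(1,H)$ and $c(\mu,H)$ lie in $\{0,m\}$. Moreover $c(\mu,H)\ge c(1,H)$, with strict inequality if $c(1,H)=0$. So $c(\mu,H)=m$.

\textbf{Step 3: $c(\mu,H)\le\|Q\|$.} This is the displacement argument of \cite{Vi92}. If $Q$ is tame, let $H'=H$. Otherwise, let $H'$ be a smooth approximation of $H$ supported in $K'\times[-1,2]$. For $u\in[0,1]$, the Hamiltonian $uH'+Q$ generates a smooth or tame isotopy, which first follows $uH'$ and then $Q$.

Its final map displaces $K'$, and trajectories starting outside $K'$ do not depend on $u$. So its contractible fixed points and their actions do not depend on $u$. By Lemma~\ref{lem:LS}(i) and Proposition~\ref{prop:spectrum}, the function $u\mapsto c(\mu,uH'+Q)$ takes values in a fixed null set. It is continuous by \eqref{eq:stability}, and hence constant. Using \eqref{eq:stability} twice more, we get
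\[
 c(\mu,H')\le c(\mu,H'+Q)+e(0,Q)=c(\mu,Q)+e(0,Q)\le e(Q,0)+e(0,Q)=\|Q\|.
\]
Letting $H'\to H$ proves the step. Thus $m\le\|Q\|$, and we let $m\to\pi r^2$.
\end{proof}

A homeomorphism other than the identity displaces a small ball. So Theorem~\ref{thm:energy} shows that Hofer's norm is non-degenerate on compactly supported tame Hamiltonian maps of $\bR^{2n}$. It also gives the non-squeezing theorem.

\begin{corollary}\label{cor:nonsqueezing}
Let $\varphi\colon B(r)\to\bR^{2n}$ be a tame symplectic embedding whose image projects into an open topological disc of area $A$ in the $(q_1,p_1)$-plane. Then $\pi r^2\le A$.
\end{corollary}
\begin{proof}
Let $r'<r$ and $K=\varphi(\overline{B(r')})$. The projection of $K$ lies in a smooth closed disc of area less than $A$. An area-preserving diffeomorphism of the plane takes this disc into a rectangle of area less than $A$. So the disc is displaced by a smooth compactly supported planar Hamiltonian of norm less than $A$.

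Multiply this Hamiltonian by a cut-off function in the other variables, with values in $[0,1]$ and equal to $1$ near the projection of $K$. The resulting $Q$ displaces $K$ and has $\|Q\|<A$. Theorem~\ref{thm:energy} gives $\pi r'^2<A$.
\end{proof}

The passage from non-squeezing to $C^0$-rigidity is Eliashberg's argument \cite{El87}, which we include for completeness.

\begin{theorem}\label{thm:C0}
Let $\varphi_k\colon U\to\bR^{2n}$ be tame symplectic embeddings that converge locally uniformly to a map $\varphi$. Then $D\varphi$ is symplectic at every point where $\varphi$ is differentiable.
\end{theorem}
\begin{proof}
We may assume that the point is $0$ and that $\varphi(0)=0$. Set $L=D\varphi(0)$. We first claim that, for linear functions $\ell_1$ and $\ell_2$,
\begin{equation}\label{eq:brackets}
 \{\ell_1\circ L,\ell_2\circ L\}=0\quad\Longrightarrow\quad\{\ell_1,\ell_2\}=0.
\end{equation}
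If not, we may assume $\{\ell_1,\ell_2\}=1$, so that $\ell=(\ell_1,\ell_2)$ is a pair of conjugate linear Darboux coordinates. The functions $\ell_i\circ L$ span an isotropic subspace. Hence there is a linear symplectic map $S$ with $|\ell(LSz)|\le|z|/4$ for all $z$. For small $r$ and large $k$, the map $\ell\circ\varphi_k\circ S$ then sends $B(r)$ into the disc of radius $r/2$. This contradicts Corollary~\ref{cor:nonsqueezing}.

By \eqref{eq:brackets}, for each $\ell_1$ the linear form $\ell_2\mapsto\{\ell_1\circ L,\ell_2\circ L\}$ is a multiple of $\ell_2\mapsto\{\ell_1,\ell_2\}$. An endomorphism for which every non-zero vector is an eigenvector is scalar. So $\{\ell_1\circ L,\ell_2\circ L\}=\kappa\{\ell_1,\ell_2\}$ for a constant $\kappa$. The same conclusion applies to the limit of $\varphi_k\times\id_{\bR^2}$, which forces $\kappa=1$.
\end{proof}

\end{document}
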